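\documentclass[twoside,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\gm}{\mathfrak m}
\newcommand{\ga}{\mathfrak a}
\newcommand{\sExt}{{\mathcal E}xt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ord}{ord}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Linear Bounds for the Regularity of Varieties\\ With Rational Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mumford proved that a smooth complex projective variety of dimension $n$ and degree $d$ has Castelnuovo-Mumford regularity at most $(n+1)(d-2)+2$. We prove the same bound for every reduced, equidimensional projective scheme with only finitely many non-rational singularities. For a nondegenerate variety of codimension $c$ with rational singularities we obtain the bound $(n-1)(d-c-1)+2$. We also give a bound linear in $d$ for Cohen-Macaulay schemes with Du Bois singularities. The main step is to show that, for a variety with rational singularities, every fiber of a generic projection to $\PP^{n+1}$ has regularity at most $n+1$.
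\end{abstract}

\section*{Introduction}

Let $X\subset\PP^r$ be a reduced, equidimensional complex projective scheme of dimension $n$, codimension $c$ and degree $d$. We write $\reg X$ for the least $m$ such that
$$
H^q(\mathcal I_X(m-q))=0\quad\hbox{for all } q\geq 1 .
$$
Eisenbud and Goto [1984] conjectured that $\reg X\leq d-c+1$ when $X$ is irreducible and nondegenerate. This holds for curves by Gruson-Lazarsfeld-Peskine [1983] and for smooth surfaces by Lazarsfeld [1987]. We assume from now on that $n,c,d\geq 2$. The basic result in arbitrary dimension is due to Mumford (see Bayer-Mumford [1993]):

\begin{theorem}\label{mumford}
If $X$ is a smooth variety, then $\reg X\leq (n+1)(d-2)+2$.
\end{theorem}

Bertram-Ein-Lazarsfeld [1991] improved this when $c\leq n$, and Kwak-Park [2020] lowered it to $n(d-2)+1$. For singular varieties the situation is very different. McCullough and Peeva [2018] showed that no polynomial in $d$ bounds the regularity of all irreducible varieties, and Choe [2022] found counterexamples to the Eisenbud-Goto conjecture for each $n\geq 3$ and $c\geq 2$. Which singularities, then, allow a bound that is linear in the degree? Eisenbud and Ulrich [2010] considered the condition
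$$
(*)\quad\hbox{$X$ has only finitely many non-rational singularities.}
$$
The earlier results closest to our question are these:
\begin{itemize}
\item If $X$ satisfies $(*)$, has codimension 2 and lies on a quadric, then $\reg X\leq d+1$ (Eisenbud-Ulrich [2010]).
\item A nondegenerate threefold with rational singularities has $\reg X\leq d-c+2$ (Niu-Park [2022]).
\item For local complete intersections with rational, or log canonical, singularities there are bounds linear in the degrees of the defining equations (Chardin-Ulrich [2002], de Fernex-Ein [2010]).
\end{itemize}
We show that $(*)$ alone is enough.

\begin{theorem}\label{main}
Suppose that $X$ satisfies $(*)$.
\begin{enumerate}
\item We have $\reg X\leq (n+1)(d-2)+2$.
\item If $X$ is irreducible and nondegenerate, then $\reg X\leq (n-1)(d-c-1)+d-1$.
\item If $X$ is irreducible and nondegenerate and all its singularities are rational, then
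$$
\reg X\leq (n-1)(d-c-1)+2 .
$$
\end{enumerate}
\end{theorem}

There is no restriction on the multiplicities or embedding dimensions of the singular points, and part 1 needs no connectedness. Part 3 applies, for instance, to every nondegenerate embedding of a variety with log terminal singularities, and it improves the bound of Kwak and Park even when $X$ is smooth. For $n=2$ it is the Eisenbud-Goto bound. For $n>2$ it falls short of that bound by the factor $n-1$ in front of $d-c-1$, and we do not prove the Eisenbud-Goto conjecture for smooth varieties.

In the first section we bound the regularity of the fibers of a generic projection $X\to\PP^{n+1}$. Beheshti and Eisenbud [2010] conjectured the bound $n+1$ for smooth $X$; for other work on these fibers in the smooth case see Mather [1973] and Ran [2022]. We prove this bound for rational singularities. We use the idea of Beheshti and Eisenbud that moving the projection forces the constants in a module of obstructions to form a submodule. Here we apply it to arcs on a resolution of $X$. The resulting inequality involves log discrepancies, as the work of Ein-Lazarsfeld-Musta\c t\u a [2004] would suggest. It is the inequality needed for the proof of the Brian\c con-Skoda theorem in Lipman-Teissier [1981] and Lipman [1994].

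In the second section we pass from the fibers to $X$. The method is that of Lazarsfeld [1987], as developed by Kwak [2000] and Niu-Park [2022]. We adapt it to allow finitely many arbitrary singular points.

Section 3 contains the proof of Theorem \ref{main}. At singular points the lengths of the fibers are not bounded in terms of $n$, but we show that their total contribution is linear in the degree. We then deduce the Eisenbud-Goto bound up to a term proportional to the largest multiplicity, a bound for the regularity of powers of an ideal of generic linear forms, and a linear bound for Cohen-Macaulay Du Bois schemes.

\section{Fibers of Generic Projections}

We write $S=\CC[x_0,\dots,x_r]$ and $P=\PP^{n+1}$, and we fix a projective resolution of singularities $\sigma:Y\to X$. A point $p\in X$ is a rational singularity if $\cO_{X,p}$ is normal and Cohen-Macaulay and $(\sigma_*\omega_Y)_p=\omega_{X,p}$. In this section $\Sigma\subset X$ is the closed set of non-rational singularities, which may have any dimension.

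Choose a finitely generated field $k\subset\CC$ over which $X$, $Y$, $\sigma$ and $\Sigma$ are defined. We call the linear forms
$$
\ell_i=\sum_j\alpha_{ij}x_j\qquad(0\leq i\leq n+1)
$$
\emph{generic} if the $\alpha_{ij}$ are algebraically independent over $k$. They then define a finite morphism $\pi:X\to P$, which we call a generic projection.

For $y\in P$ let $Z_y$ be the scheme-theoretic fiber. Let $t(y)$ be the transcendence degree over $k(\alpha)$ of the field generated by the affine coordinates of $y$. For $p\in Z_y$ let $\lambda_p$ be the least integer such that $\gm_p^{\lambda_p}\cO_{Z_y,p}=0$. Finally, set
$$
C_j=\coker\Bigl(\bigoplus_{i\leq j}S_i\otimes\cO_P(-i)\longrightarrow\pi_*\cO_X\Bigr).
$$
The fiber $C_j(y)$ of this sheaf is the cokernel of $S_j\to H^0(\cO_{Z_y}(j))$.

\begin{theorem}\label{fibers}
If $\pi$ is generic and $y\notin\pi(\Sigma)$, then
$$
\sum_{p\in Z_y}\lambda_p\leq n+1-t(y).
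$$
\end{theorem}

\begin{corollary}\label{support}
If $\pi$ is generic, then $\Supp C_j\setminus\pi(\Sigma)$ has dimension at most $n-1-j$. In particular it is empty for $j\geq n$, so $\reg Z_y\leq n+1$ for all $y\notin\pi(\Sigma)$.
\end{corollary}

\begin{proof}[Proof of the Corollary]
Fix $p\in Z_y$, and for every other point $q\in Z_y$ choose a linear form $h_q$ vanishing at $q$ but not at $p$. The forms in $S_{\lambda_p-1}\prod_qh_q^{\lambda_q}$ vanish in each $\cO_{Z_y,q}$ and map onto $\cO_{Z_y,p}$. Thus $C_j(y)=0$ whenever $j\geq\sum\lambda_p-1$.

By the Theorem, every point $y$ of $\Supp C_j\setminus\pi(\Sigma)$ therefore has $t(y)\leq n-1-j$. This locally closed set is defined over $k(\alpha)$. If it is not empty, it contains a complex point $y$ for which $t(y)$ equals its dimension.
\end{proof}

By a \emph{divisorial valuation centered at $p$} we mean $v=\ord_E$, where $Y'\to Y$ is projective and birational, $Y'$ is smooth, and $E\subset Y'$ is a prime divisor mapping to $p$. We set
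$$
A(v)=1+\ord_E K_{Y'/Y}.
$$
Note that this is the log discrepancy with respect to $Y$, not $X$. The next result needs no hypothesis on the singularities.

\begin{proposition}\label{arcs}
Let $\pi$ be generic, let $y\in P$, and let $I$ be the ideal of $Z_y$ in $X$. For each $p\in Z_y$ let $v_p$ be a divisorial valuation centered at $p$. There are integers $u_p$ such that $\sum_pu_p\leq n+1-t(y)$ and
$$
u_p\,v_p(\gm_p)\geq\max\{\,v_p(I),\ (n+1)v_p(I)-A(v_p)\,\}.
$$
\end{proposition}

\begin{proof}
After renumbering we may assume that $y=(1,y_1,\dots,y_{n+1})$. Let $B$ be the coordinate ring of the affine scheme $X\setminus V(\ell_0)$. It is generated by the functions $x_j/\ell_0$. Set $f_i=\ell_i/\ell_0$ for $1\leq i\leq n+1$, so that $I$ is generated by the $f_i-y_i$.

We first attach a module to each $p$. Write $v=v_p=\ord_E$ and $\kappa=v(I)$. At a general point of $E$ choose local coordinates $z,z_2,\dots,z_n$ on $Y'$ with $E=V(z)$. At this point $I$, $\gm_p$ and the Jacobian determinant of $Y'\to Y$ generate the ideals $(z^\kappa)$, $(z^{v(\gm_p)})$ and $(z^{A(v)-1})$. The $z$-axis gives an arc $\gamma:\Spec\CC[[z]]\to Y$. Define
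$$
M_p=\coker\Bigl(df:\gamma^*T_Y\longrightarrow\bigl(\CC[[z]]/(z^\kappa)\bigr)^{n+1}\Bigr),
\qquad df(\xi)=(\xi f_1,\dots,\xi f_{n+1}).
$$
Since $\gamma^*T_Y$ has rank $n$, the image of $df$ has length at most $n\kappa$. The vector fields $z\,\partial/\partial z,\ \partial/\partial z_2,\dots,\partial/\partial z_n$ generate a submodule of $\gamma^*T_Y$ of colength $A(v)$. They preserve the ideal $(z^\kappa)$, which contains the $f_i-y_i$, so this submodule lies in the kernel of $df$. Hence the image also has length at most $A(v)$, and
\begin{equation}\label{lower}
\dim_\CC M_p\geq\max\{\kappa,\ (n+1)\kappa-A(v)\}.
\end{equation}

Through the arcs, $M=\bigoplus_pM_p$ is a $B$-module. Let $U$ be the image of the diagonal map $\CC^{n+1}\to M$ given by the constant vectors. We claim that $U$ is a $B$-submodule of dimension at most $n+1-t(y)$.

Let $D$ be a $k$-derivation of $\CC$, acting on $\CC[[z]]$ through the coefficients. Write $Y=Y_0\times_k\CC$. On the local functions of $Y_0$ the map $D\circ\gamma^*$ is a $k$-derivation, so it defines an element $\xi\in\gamma^*T_Y$. For a local function $g$ on $Y$ we have
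$$
D(\gamma^*g)=\xi g+\gamma^*(g^D),
$$
where $g\mapsto g^D$ is the derivation $1\otimes D$ of $\cO_Y$. Apply $D$ to the congruences $\gamma^*f_i\equiv y_i \bmod z^\kappa$, for all the arcs at once. We obtain
\begin{equation}\label{derive}
(f_1^D,\dots,f_{n+1}^D)=(Dy_1,\dots,Dy_{n+1})\quad\hbox{in } M .
\end{equation}
The right side is a constant vector, and it is the same for all $p$.

In characteristic zero a derivation can be prescribed freely on algebraically independent elements. Given $i\geq1$ and $j$, choose $D$ with $D\alpha_{ij}=1$ and with value 0 on all the other coefficients. The left side of (\ref{derive}) is then $x_j/\ell_0$ times the $i$-th basis vector. Thus $(x_j/\ell_0)U\subset U$, and $U$ is a submodule. Next let $D$ range over the derivations that vanish on $k(\alpha)$. The left side of (\ref{derive}) is now zero, while the vectors on the right span a subspace of $\CC^{n+1}$ of dimension $t(y)$. This proves the claim.

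The $M_p$ are supported at distinct points, so $U=\bigoplus U_p$ with $U_p\subset M_p$. Set $u_p=\dim_\CC U_p$. The $B$-module $U_p$ contains the images of the basis vectors, so it generates $M_p$ over $\CC[[z]]$. By Nakayama's Lemma, $\CC[[z]]/(z^\kappa)$ is generated over $B$ by the $z^s$ with $0\leq s<v(\gm_p)$. Therefore $\dim_\CC M_p\leq u_p\,v(\gm_p)$, and (\ref{lower}) completes the proof.
\end{proof}

\begin{lemma}\label{skoda}
Let $p\in X$ be a rational singularity, let $I\subset R=\cO_{X,p}$ be an $\gm_p$-primary ideal, and let $h\in R\setminus I$. There is a divisorial valuation $v$ centered at $p$ such that
$$
v(h)+A(v)\leq n\,v(I).
$$
\end{lemma}

\begin{proof}
Choose $Y'\to Y$ as above so that $I\cO_{Y'}=\cO_{Y'}(-D)$ is invertible, and base change to $\Spec R$. Let $J\subset I$ be a reduction generated by $n$ elements. These elements generate $\cO_{Y'}(-D)$, so their Koszul complex gives an exact sequence
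$$
0\to\omega_{Y'}\to\omega_{Y'}(-D)^{n}\to\cdots\to\omega_{Y'}(-(n-1)D)^{n}\to\omega_{Y'}(-nD)\to0 .
$$
The divisor $-D$ is relatively nef and $Y'\to\Spec R$ is birational. By the relative Kawamata-Viehweg theorem, no term has higher cohomology. Hence
$$
H^0(\omega_{Y'}(-nD))=J\,H^0(\omega_{Y'}(-(n-1)D))\subset J\omega_R .
$$

Suppose that the inequality of the Lemma fails for every component of $D$. Then ${\rm div}(h)+K_{Y'/Y}\geq nD$. Since $p$ is a rational singularity, every element of $\omega_R$ is a regular form on $Y$, so on $Y'$ it vanishes along $K_{Y'/Y}$. It follows that $h\,\omega_R\subset J\omega_R$. As $R$ is Cohen-Macaulay, $\omega_R/J\omega_R$ is the canonical module of the artinian ring $R/J$, and is faithful over that ring. Thus $h\in J\subset I$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fibers}]
Let $I$ be the ideal of $Z_y$. For each $p\in Z_y$ apply Lemma \ref{skoda} to an element of $\gm_p^{\lambda_p-1}$ that is not in $I_p$. This gives a valuation $v_p$ with $(\lambda_p-1)v_p(\gm_p)+A(v_p)\leq n\,v_p(I)$. Since $v_p(I)\geq v_p(\gm_p)$, we get
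$$
(n+1)v_p(I)-A(v_p)\geq\lambda_p\,v_p(\gm_p).
$$
The integers of Proposition \ref{arcs} therefore satisfy $u_p\geq\lambda_p$.
\end{proof}

\section{From the Fibers to the Regularity}

In this section we assume only that $X$ is Cohen-Macaulay outside a finite set $\Sigma$, and that its dualizing sheaf satisfies
\begin{equation}\label{kodaira}
H^q(\omega_X(m))=0\quad\hbox{for all } q\geq1,\ m\geq1 .
\end{equation}
Both conditions follow from $(*)$, with $\Sigma$ as in Section 1. Indeed, the Grauert-Riemenschneider theorem gives the vanishing for $\sigma_*\omega_Y$, and $\omega_X/\sigma_*\omega_Y$ has finite support.

Let $\pi:X\to P$ be a generic projection and set $T=\CC[\ell_0,\dots,\ell_{n+1}]$. Complete the $\ell_i$ to a basis of $S_1$ by forms $w_1,\dots,w_{c-1}$. Nonzero forms $g_1,\dots,g_\rho\in S$ define an exact sequence of sheaves on $P$,
$$
0\to E\to F=\bigoplus_i\cO_P(-\deg g_i)\to\pi_*\cO_X\to C\to0 .
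$$
We consider two cases, and define a number $a$ accordingly:
\begin{itemize}
\item $a=1$, and at most one of the $g_i$ has degree 0.
\item $a=2$, the scheme $X$ is irreducible and nondegenerate, and the $g_i$ of degree at most 1 are exactly $1,w_1,\dots,w_{c-1}$.
\end{itemize}
In either case $d\geq a+1$, and we set
$$
\Delta=d+\sum_i(\deg g_i-a).
$$

\begin{theorem}\label{global}
With this notation:
\begin{enumerate}
\item If $C=0$, then $\reg X\leq\Delta+a$, and
$$
H^0(\cO_X(m))=\sum_iT_{m-\deg g_i}\,g_i\quad\hbox{for } m\geq\Delta+a-1.
$$
\item If $\Supp C\subset\pi(\Sigma)$, then $\reg X\leq\Delta+d-1$.
\end{enumerate}
\end{theorem}

The proof rests on the properties of the sheaf $G=E^*(-a)$.

\begin{lemma}\label{dual}
Suppose that $\Supp C$ has codimension at least 3 in $P$.
\begin{enumerate}
\item The sheaf $E$ is reflexive, and $G$ is $0$-regular, of rank $\rho$, with $c_1(G)=\Delta$.
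\item There is an inclusion $C\subset\sExt^1(E^*,\cO_P)$. Outside $\pi(\Sigma)$ it is an equality, and $E^*$ has local projective dimension at most 1 there.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N\subset\pi_*\cO_X$ be the image of $F$. All its associated points have codimension 1, so $E$ is reflexive. Also $c_1(N)=d$, which gives $c_1(G)=\Delta$. By the hypothesis on $C$, and duality for the finite map $\pi$,
$$
\sExt^1(N,\cO_P)=\sExt^1(\pi_*\cO_X,\cO_P)=\pi_*\omega_X(n+2).
$$
Calling this sheaf $W$, we have an exact sequence
\begin{equation}\label{dualseq}
0\to F^*\to E^*\to W\to0 .
\end{equation}

We must show that $H^q(E^*(-a-q))=0$ for $q\geq1$. For $q\leq n+1-a$ this follows from (\ref{kodaira}) and (\ref{dualseq}). For $q=n+1$ the group is dual to $H^0(E(a-1))$. This vanishes, since in both cases the $g_i$ satisfy no $T$-linear relation of degree $a-1$ on $X$.

There remains the case $a=2$, $q=n$. Consider the exact sequence
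$$
0\to H^n(E^*(-n-2))\to H^n(\omega_X)\to H^{n+1}(F^*(-n-2))\to H^{n+1}(E^*(-n-2)).
$$
The last three terms are dual to $\Hom(\omega_X,\omega_X)=\CC$, to $H^0(F)=\CC$, and to $H^0(E)=0$. So the first term is zero, and part 1 is proved.

Dualizing (\ref{dualseq}) shows that $\sExt^1(E^*,\cO_P)$ is the cokernel of $F\to\sExt^1(W,\cO_P)$. Up to sign this map is the composite of $F\to\pi_*\cO_X$ with the biduality map $\pi_*\cO_X\to\sExt^1(W,\cO_P)$. The biduality map is injective because $\pi_*\cO_X$ is pure of codimension 1. Outside $\pi(\Sigma)$ the sheaves $\pi_*\cO_X$ and $W$ are Cohen-Macaulay. There the biduality map is an isomorphism and $W$ has projective dimension at most 1. Part 2 follows.
\end{proof}

\begin{lemma}\label{tensor}
Let $G$ be a $0$-regular torsion free sheaf on $P$ of rank $\rho\geq1$, with $c_1(G)=\Delta$. Suppose that $G$ is locally free outside a finite set.
\begin{enumerate}
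\item The sheaf $G^*$ is $\Delta$-regular.
\item The sheaf $\sExt^1(G,\cO_P)$ is annihilated by a $\Delta$-regular ideal sheaf $\ga$ of finite colength.
\end{enumerate}
\end{lemma}

\begin{proof}
Being $0$-regular, $G$ has a resolution whose $i$-th term is a sum of copies of $\cO_P(-i)$; see Lazarsfeld [2004], Section 1.8. A tensor power of this resolution is a complex with terms of the same form. Its zeroth homology is the corresponding tensor power of $G$, and its higher homology has finite support. The hypercohomology spectral sequences now show that the tensor powers of $G$ are $0$-regular. So are the exterior powers, which are direct summands.

We have $(\wedge^\rho G)^{**}=\cO_P(\Delta)$. The natural maps
$$
\wedge^{\rho-1}G\to G^*(\Delta)\qquad\hbox{and}\qquad\det:\wedge^\rho G\to\cO_P(\Delta)
$$
are isomorphisms outside a finite set. Hence $G^*(\Delta)$ and the image of $\det$, which we call $\ga(\Delta)$, are $0$-regular.

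Given local sections $s_1,\dots,s_\rho$ of $G$, Cramer's rule reads
$$
\det(s_1,\dots,s_\rho)\,s=\sum_i\det(s_1,\dots,s_{i-1},s,s_{i+1},\dots,s_\rho)\,s_i .
$$
It holds generically, and hence everywhere since $G$ is torsion free. So multiplication by $\det(s_1,\dots,s_\rho)$ on $G$ factors locally through a free module. Thus $\ga$ annihilates $\sExt^1(G,\cO_P)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
In both parts $C$ has finite support and $\dim P\geq3$, so Lemma \ref{dual} applies. The sheaf $E$ is locally free outside $\pi(\Sigma)$. By Lemma \ref{tensor}, $E=G^*(-a)$ is $(\Delta+a)$-regular.

Let $N$ again be the image of $F$. For $1\leq q\leq n$ the group $H^q(N(m))$ injects into $H^{q+1}(E(m))$ and maps onto $H^q(\cO_X(m))$. Thus $\cO_X$ is $(\Delta+a-1)$-regular. Moreover $H^0(F(m))\to H^0(N(m))$ is surjective for $m\geq\Delta+a-1$. This proves part 1.

For part 2, recall that $d-2\geq a-1$. It therefore suffices to show that $S_m$ maps onto $H^0(C(m))$ for $m\geq\Delta+d-2$.

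The homogeneous coordinate ring $S_X$ is generated over $T$ in degrees at most $d-1$, by an argument of Vasconcelos [1996]. Namely, $S_X$ is torsion free of rank $d$ over the Noether normalization $\CC[\ell_0,\dots,\ell_n]$. The characteristic polynomial of a linear form shows that its $d$-th power lies in $(\ell_0,\dots,\ell_n)S_X$, and such powers span $S_d$.

By Lemmas \ref{dual} and \ref{tensor}, the ideal $\ga$ annihilates $C$. We thus have a surjection of sheaves of finite length
$$
\bigoplus_{j\leq d-1}S_j\otimes(\cO_P/\ga)(m-j)\longrightarrow C(m).
$$
If $m\geq\Delta+d-2$, then $m-j\geq\Delta-1$ for all these $j$, so $T_{m-j}$ maps onto $H^0((\cO_P/\ga)(m-j))$. The assertion follows.
\end{proof}

\section{Bounds That Are Linear in the Degree}

Until Theorem \ref{dubois} we assume $(*)$, and $\Sigma$ is the finite set of non-rational singularities. Let $\pi$ be generic. We take $a=1$ or $a=2$, the latter only if $X$ is irreducible and nondegenerate.

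We start from the list of all monomials of degree at most $a$ in $w_1,\dots,w_{c-1}$. For this list the cokernel $C$ of Section 2 is $C_a$, and the number $\Delta$ is
$$
\delta_1=d-1\quad\hbox{if } a=1,\qquad\qquad \delta_2=d-c-1\quad\hbox{if } a=2 .
$$
We first bound the number of generators that are missing at each point.

\begin{proposition}\label{missing}
If $y\notin\pi(\Sigma)$, then $\dim C_1(y)\leq d-2$. If in addition $X$ is irreducible and nondegenerate, then $\dim C_2(y)\leq d-c-1$.
\end{proposition}

\begin{proof}
Let $L\subset P$ be a line through $y$ that misses $\pi(\Sigma)$ and is not contained in $\pi(X)$. Then $\pi^{-1}(L)$ is a finite linear section of $X$ lying in the Cohen-Macaulay locus, so it has length $d$. Hence $Z_y$ has length at most $d$. If $C_1(y)\neq0$, then $Z_y$ spans at least a line, and the first inequality follows.

For the second, let $G$ be the sheaf of Section 2 for the list of monomials of degree at most 2. By Corollary \ref{support} the support of $C_2$ has codimension at least 3, so Lemma \ref{dual} applies. Thus $G$ is globally generated, $c_1(G)=\delta_2$, and $G$ has projective dimension at most 1 along $L$. Since $G$ is locally free at the general point of $L$, a two-term locally free resolution of $G$ remains exact on $L$. So $G|_L$ has degree $\delta_2$. Its locally free part is globally generated and has non-negative degree. Its torsion therefore has length at most $\delta_2$, and
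$$
\dim G(y)-\rho\leq\delta_2 .
$$
The left side is the rank of the first syzygy module in a minimal resolution of $G_y$. This is the minimal number of generators of $\sExt^1(G,\cO_P)_y$, which equals $\dim C_2(y)$ by Lemma \ref{dual}.
\end{proof}

Next we supply the missing generators at all points simultaneously.

\begin{proposition}\label{supply}
Suppose that $\dim C_a(y)\leq b$ for all $y\notin\pi(\Sigma)$. There are forms $h_i$, with $a<\deg h_i\leq n$, that generate $C_a$ outside $\pi(\Sigma)$ and satisfy
$$
\sum_i(\deg h_i-a)\leq(n-a)b .
$$
\end{proposition}

\begin{proof}
We work on $P\setminus\pi(\Sigma)$. Let $s\geq a$ be the least integer such that $C_s=0$ there. By Corollary \ref{support} we have $s\leq n$, and we may assume $s>a$. The Hilbert function of a finite scheme increases strictly until it reaches the length of the scheme. For $j>a$ and $y\in\Supp C_{j-1}$ this gives
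$$
\dim C_{j-1}(y)\leq b+a+1-j .
$$
In particular $s-a\leq b$. For $a<j\leq s$ set
$$
N_j=(b+a+1-j)+(n-j).
$$
These numbers are positive and decreasing. By Corollary \ref{support}, the pairs consisting of a point $y$ and a hyperplane in $C_{j-1}(y)$ form a family of dimension at most $N_j-1$.

Choose general forms $h_i$ of degrees between $a+1$ and $s$, so that exactly $N_j$ of them have degree at least $j$. If they fail to generate $C_a$ at $y$, some nonzero functional $\eta$ on $C_a(y)$ vanishes on all of them. Let $j$ be the least integer such that $\eta$ is nonzero on the image of $S_j$. Then $a<j\leq s$, and $\eta$ defines a hyperplane in $C_{j-1}(y)$. A fixed pair $(y,\eta)$ imposes one nontrivial linear condition on each of the $N_j$ forms of degree at least $j$. As these pairs move in a family of dimension less than $N_j$, no such pair exists for general $h_i$.

Finally,
$$
\sum_i(\deg h_i-a)=\sum_{j=a+1}^sN_j=(s-a)(b+n-s)=(n-a)b-(b-s+a)(n-s),
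$$
and the last product is non-negative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Add the forms of Proposition \ref{supply} to the list of monomials of degree at most $a$. For the new list we have $\Supp C\subset\pi(\Sigma)$ and
\begin{equation}\label{Delta}
\Delta\leq\delta_a+(n-a)b .
\end{equation}
For $a=1$ we may take $b=d-2$ by Proposition \ref{missing}. Part 2 of Theorem \ref{global} gives
$$
\reg X\leq 2(d-1)+(n-1)(d-2)=(n+1)(d-2)+2 .
$$
For $a=2$ we may take $b=d-c-1$, so that $\Delta\leq(n-1)(d-c-1)$. Theorem \ref{global} gives $\reg X\leq\Delta+d-1$ in general, and $\reg X\leq\Delta+2$ when $\Sigma$ is empty.
\end{proof}

When the multiplicities or the ambient dimension are bounded, the same argument misses the Eisenbud-Goto bound only by a constant. For smooth $X$, Beheshti and Eisenbud [2010] observed that a bound of this shape, with a constant depending on $n$ and $r$, would follow from their conjecture.

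\begin{corollary}\label{additive}
Let $X$ be irreducible and nondegenerate, with rational singularities of multiplicity at most $\mu$. Then
$$
\reg X\leq d-c+1+(n-2)\min\Bigl\{(n+1)^n\mu,\ \binom{r-1}{n}\Bigr\}.
$$
\end{corollary}

\begin{proof}
By (\ref{Delta}) and Theorem \ref{global} it suffices to show that the minimum bounds the length of every fiber $Z_y$. In the Cohen-Macaulay ring $\cO_{X,p}$ the colength of an $\gm_p$-primary ideal is at most its multiplicity. The ideal of $Z_y$ contains $\gm_p^{\lambda_p}$, so its multiplicity is at most $\lambda_p^n\mu$. Theorem \ref{fibers} now gives the first bound. The second holds because $Z_y$ lies in a linear space of dimension $c-1$ and $C_n=0$.
\end{proof}

Eisenbud and Harris [2010] identified the constant term of the asymptotic regularity of the powers of an ideal of linear forms with the largest regularity of a fiber, minus one. In our situation this constant is thus at most $n$. The proof also shows from which power on the bound holds, a question of the kind studied in Eisenbud-Ulrich [2010].

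\begin{corollary}\label{powers}
Let $X$ be irreducible and nondegenerate, with rational singularities. Let $\gm$ be the homogeneous maximal ideal of $S_X$, and let $I\subset S_X$ be generated by $n+2$ generic linear forms. If $m\geq1$ and $m\geq(n-1)(d-c-2)$, then
$$
\gm^{m+n}\subset I^m\qquad\hbox{and}\qquad\reg I^m\leq m+n .
$$
\end{corollary}

\begin{proof}
Use the list from the proof of Theorem \ref{main} with $a=2$. All its members have degree at most $n$, and $m+n\geq\Delta+1$. Part 1 of Theorem \ref{global} shows that $(S_X)_{m+n}\subset I^m$ and $\reg S_X\leq m+n$. It remains to note that $\reg I^m\leq\max\{\reg S_X,\ 1+\reg S_X/I^m\}$.
\end{proof}

We finish with a class of schemes whose non-rational locus may have any dimension. We use two facts about Du Bois singularities:
\begin{itemize}
\item A Cohen-Macaulay projective scheme with Du Bois singularities satisfies the Kodaira vanishing (\ref{kodaira}). See Koll\'ar [1995], Chapters 9 and 12, or Kov\'acs-Schwede [2011].
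\item If $J$ is an ideal generated by $n$ elements in a local ring with Du Bois singularities, then the integral closure of $J^{n+1}$ is contained in $J$. This is due to Ma-McDonald-R.G.-Schwede [2025].
\end{itemize}

\begin{theorem}\label{dubois}
If $X$ is Cohen-Macaulay and has Du Bois singularities, then
$$
\reg X\leq(n+1)^2(d+n).
$$
\end{theorem}

\begin{proof}
Let $I$ be the ideal of a fiber $Z_y$ of a generic projection. For $p\in Z_y$ let $\nu_p$ be the least integer such that $\gm_p^{\nu_p}$ lies in the integral closure of $I_p$. There is a divisorial valuation $v_p$ centered at $p$ with $(\nu_p-1)v_p(\gm_p)<v_p(I)$. In Proposition \ref{arcs} we then have $u_p\geq\nu_p$, so $\sum\nu_p\leq n+1$.

Apply the second fact above to a reduction of $I_p$ with $n$ generators. It gives $\lambda_p\leq(n+1)\nu_p$, and hence $\sum\lambda_p\leq(n+1)^2$. As in the proof of Corollary \ref{support}, it follows that $C_j=0$ for $j=(n+1)^2-1$.

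As in Proposition \ref{missing}, every fiber has length at most $d$. The pairs consisting of a point $y$ and a hyperplane in $H^0(\cO_{Z_y})$ therefore form a family of dimension less than $d+n$. So $d+n$ general forms of degree $j$ generate $\pi_*\cO_X$. Now apply part 1 of Theorem \ref{global} to these forms, with $a=1$ and with the finite set $\Sigma$ of Section 2 empty. We obtain
$$
\reg X\leq d+(j-1)(d+n)+1\leq(n+1)^2(d+n).\qedhere
$$
\end{proof}

\section*{References}
\small
\begin{description}
\item D. Bayer and D. Mumford [1993], What can be computed in algebraic geometry?, in \emph{Computational algebraic geometry and commutative algebra}, Cambridge Univ. Press.
\item R. Beheshti and D. Eisenbud [2010], Fibers of generic projections, \emph{Compos. Math.} 146.
\item A. Bertram, L. Ein and R. Lazarsfeld [1991], Vanishing theorems, a theorem of Severi, and the equations defining projective varieties, \emph{J. Amer. Math. Soc.} 4.
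\item M. Chardin and B. Ulrich [2002], Liaison and Castelnuovo-Mumford regularity, \emph{Amer. J. Math.} 124.
\item J. Choe [2022], Castelnuovo-Mumford regularity of unprojections and the Eisenbud-Goto regularity conjecture, arXiv:2206.06151.
\item T. de Fernex and L. Ein [2010], A vanishing theorem for log canonical pairs, \emph{Amer. J. Math.} 132.
\item L. Ein, R. Lazarsfeld and M. Musta\c t\u a [2004], Contact loci in arc spaces, \emph{Compos. Math.} 140.
\item D. Eisenbud and S. Goto [1984], Linear free resolutions and minimal multiplicity, \emph{J. Algebra} 88.
\item D. Eisenbud and J. Harris [2010], Powers of ideals and fibers of morphisms, \emph{Math. Res. Lett.} 17.
\item D. Eisenbud and B. Ulrich [2010], Stabilization of the regularity of powers of an ideal, arXiv:1012.0951.
\item L. Gruson, R. Lazarsfeld and C. Peskine [1983], On a theorem of Castelnuovo, and the equations defining space curves, \emph{Invent. Math.} 72.
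\item J. Koll\'ar [1995], \emph{Shafarevich maps and automorphic forms}, Princeton Univ. Press.
\item S. Kov\'acs and K. Schwede [2011], Hodge theory meets the minimal model program: a survey of log canonical and Du Bois singularities, in \emph{Topology of stratified spaces}, MSRI Publ. 58.
\item S. Kwak [2000], Generic projections, the equations defining projective varieties and Castelnuovo regularity, \emph{Math. Z.} 234.
\item S. Kwak and J. Park [2020], A bound for Castelnuovo-Mumford regularity by double point divisors, \emph{Adv. Math.} 364.
\item R. Lazarsfeld [1987], A sharp Castelnuovo bound for smooth surfaces, \emph{Duke Math. J.} 55.
\item R. Lazarsfeld [2004], \emph{Positivity in algebraic geometry I}, Springer.
\item J. Lipman [1994], Adjoints of ideals in regular local rings, \emph{Math. Res. Lett.} 1.
\item J. Lipman and B. Teissier [1981], Pseudo-rational local rings and a theorem of Brian\c con-Skoda about integral closures of ideals, \emph{Michigan Math. J.} 28.
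\item L. Ma, P. McDonald, R. R.G. and K. Schwede [2025], The Brian\c con-Skoda theorem for pseudo-rational and Du Bois singularities and uniformity in excellent rings, arXiv preprint.
\item J. Mather [1973], Generic projections, \emph{Ann. of Math.} 98.
\item J. McCullough and I. Peeva [2018], Counterexamples to the Eisenbud-Goto regularity conjecture, \emph{J. Amer. Math. Soc.} 31.
\item W. Niu and J. Park [2022], A Castelnuovo-Mumford regularity bound for threefolds with rational singularities, arXiv:2203.04601.
\item Z. Ran [2022], On the size and local equations of fibres of general projections, arXiv:2205.06751.
\item W. Vasconcelos [1996], The reduction number of an algebra, \emph{Compositio Math.} 104.
\end{description}

\end{document}
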